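\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SU}{\operatorname{SU}(n,1)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Random walks in complex hyperbolic space]{The singularity conjecture for discrete subgroups of $\mathrm{SU}(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the singularity conjecture of Kaimanovich and Le Prince for discrete groups of complex hyperbolic isometries: if the support of a finitely supported probability measure generates a non-elementary discrete subgroup of $\SU$, $n\geq 2$, then its hitting measure is singular with respect to Lebesgue measure. This covers every cocompact lattice, and neither symmetry nor generation as a semigroup is assumed. The proof uses Furstenberg's correspondence between random walks and the geodesic flow. A walk with non-singular hitting measure reproduces the Liouville current exactly, and finite support then bounds certain determinants of the Liouville kernel. A computation on the Heisenberg group shows that this bound fails by a logarithm.
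\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s.introduction}

By a theorem of H. Furstenberg~\cite{Fu}, every lattice of a semisimple Lie group carries a random walk which hits the boundary according to Lebesgue measure. Such a walk is a discrete substitute for the ambient geometry, and it has served several purposes, among them:
\begin{itemize}
\item early rigidity theorems for lattices~\cite{Fu},
\item the discretization of Brownian motion and of harmonic functions~\cite{LS},
\item the criterion of A. Eskin and C. Matheus~\cite{EM} for the simplicity of the Lyapunov exponents of Teichm\"uller curves.
\end{itemize}

The step distributions used in these works have infinite support. V. Kaimanovich and V. Le Prince~\cite{KLP} conjectured that finite support always leads to a \emph{singular} hitting measure. This can fail when the support generates a dense subgroup~\cite{BPS,Bou}, and the name \emph{singularity conjecture} now refers to the case of discrete subgroups of semisimple Lie groups (see~\cite{KZ}).

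In rank one, the literature treats three situations. Groups of infinite covolume are covered by the work of D. Kim and A. Zimmer~\cite{KZ}. For lattices with cusps, singularity goes back to Y. Guivarc'h and Y. Le Jan~\cite{GLJ} for surfaces; see I. Gekhtman and G. Tiozzo~\cite{GT} for pinched negative curvature. The cocompact case was reached only recently. T. B\'enard~\cite{Be} and, independently, P. Kosenko and G. Tiozzo~\cite{KT} settled it for Fuchsian groups. N. Bogachev~\cite{Bog} then treated all cocompact Kleinian groups and further classes of real hyperbolic lattices.

These results on cocompact lattices all take place in \emph{real} hyperbolic space. Complex hyperbolic space of dimension $n\geq2$ differs from it in two relevant ways. It has no totally geodesic real hypersurface along which the paths of a walk could be cut. Also, its boundary has Hausdorff dimension $2n$ but topological dimension $2n-1$, so that a lattice has more points at a given scale than a smooth function on the boundary has degrees of freedom.

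In this paper we prove the conjecture for \emph{all} non-elementary discrete subgroups of $\SU$, $n\geq2$. We start from the idea of~\cite{EM}, attributed there to A. Furman: when the hitting measure is absolutely continuous, random paths follow Lebesgue-typical geodesics, so information passes between the walk and the geodesic flow without any coding. Eskin and Matheus transfer Lyapunov exponents in this way. What we transfer is the fact that the walk has finitely many states per unit volume and takes bounded steps. This becomes an upper bound for determinants of the kernel of the Liouville current, a statement in which the walk no longer appears. At a single scale, the determinants we produce have exactly the order allowed by this bound. Different scales, however, occupy different frequencies along the center of the Heisenberg group, so their contributions add up and the bound is violated.

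The comparison of the current of a random walk with the Liouville current by means of Fourier analysis is also the method of~\cite{KT}. The current itself goes back to Kaimanovich~\cite{Ka}, and our exponential weights are those of J.-M. Combes and L. Thomas~\cite{CT}.

The paper is arranged in the following way. Section~\ref{s.criterion} recalls the necessary geometry, identifies the current of the walk, and proves the determinant criterion (Theorem~\ref{t.criterion}). Section~\ref{s.application} applies the criterion to obtain the main result (Theorem~\ref{t.main}). Section~\ref{s.entropy} draws a consequence for entropy and dimension.

\begin{remark}
We work in $\SU$ in order to have matrices. The results hold equally for $\operatorname{PU}(n,1)$, since arbitrary lifts of the elements of the support generate a discrete group and define the same walk on the symmetric space.
\end{remark}

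\section{Hitting measures and the Liouville current}\label{s.criterion}

\subsection{Complex hyperbolic space and the Heisenberg group}
The material of this subsection can be found in W. Goldman's book~\cite{Go}.

Let $X$ be complex hyperbolic space of dimension $n\geq2$, with sectional curvature in $[-4,-1]$ and base point $o$, and put $Q=2n$. Its boundary is $\partial X=N\cup\{\infty\}$, where $N=\C^{n-1}\times\R$ is the Heisenberg group with the law
$$(z,t)(z',t')=(z+z',\,t+t'+2\im\langle z,z'\rangle),\qquad \langle z,z'\rangle=\textstyle\sum_j z_j\overline{z'_j}.$$
Lebesgue measure is a Haar measure on $N$. The gauge $|(z,t)|=(|z|^4+t^2)^{1/4}$ defines the left-invariant \emph{Kor\'anyi metric} $\varrho(p,p')=|p'^{-1}p|$. Distances in $N$ always refer to $\varrho$.

We identify $X$ with $N\times(0,\infty)$. The point $(p,h)$, of \emph{height} $h$, is the image of $o$ under the dilation $(z,t)\mapsto(hz,h^2t)$ followed by left translation by $p$. These maps act isometrically on $X$, and one has the following facts.
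\begin{itemize}
\item[(a)] The volume of $X$ is a multiple of $h^{-Q-1}\,dp\,dh$. A sequence $(p_k,h_k)$ tends to $\eta\in N$ if and only if $p_k\to\eta$ and $h_k\to0$.
\item[(b)] The visual probability measure seen from $(p,h)$ has density $O(h^{-Q})$ on $N$.
\item[(c)] For $g\in\SU$, the height of $go$ is $1/\|g^{-1}v\|$, where $v\in\C^{n+1}$ is a unit vector representing $\infty$.
\item[(d)] For each $r\geq1$ there is $C_0\geq1$ such that $h'\leq C_0h$ and $\varrho(p,p')\leq C_0h$ whenever $(p,h)$ and $(p',h')$ are at distance at most $r$ in $X$.
\end{itemize}

An oriented geodesic is determined by its endpoints $(\xi,\eta)$. The Liouville measure on $T^1X$ is the product of length along geodesics with the $\SU$-invariant measure
$$\Theta(\xi,\eta)\,d\xi\,d\eta,\qquad \Theta(\xi,\eta):=\varrho(\xi,\eta)^{-2Q},$$
which is called the \emph{Liouville current}.

\subsection{Random walks, trajectories and geodesics}
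Let $\mu$ be a finitely supported probability measure on $\SU$ whose support generates, as a group, a non-elementary discrete group $\Gamma$. The random walk is $\gamma_{k+1}=\gamma_kg_{k+1}$, where the $g_k$ are independent with law $\mu$. Replacing $\mu$ by $(\mu+\delta_e)/2$ only inserts pauses in the paths, so we assume $\mu(e)>0$.

Since $\Gamma$ is not amenable, Kesten's theorem shows that the Markov operator has norm $\theta<1$ on $\ell^2(\Gamma)$. Hence the Green function
$$G(\gamma,\gamma')=\sum_{k\geq0}\mu^{*k}(\gamma^{-1}\gamma')$$
is a bounded operator on $\ell^2(\Gamma)$. Moreover $\mu^{*k}(\gamma)\leq\theta^k$, while the orbit $\Gamma o$ grows at most exponentially, so $\gamma_ko$ escapes at linear speed. The steps being bounded, $\gamma_ko$ converges almost surely to a point $\eta\in\partial X$. The law $\nu$ of $\eta$, for $\gamma_0=e$, is the \emph{hitting measure}. We write $\check\nu$ for the hitting measure of $\check\mu(g):=\mu(g^{-1})$.

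The measure $\nu$ is either singular or absolutely continuous. Indeed, its absolutely continuous part $\nu_a$ satisfies $\mu*\nu_a=\nu_a$, and $\gamma_k\nu_a\to\nu_a(\partial X)\delta_\eta$ almost surely. Taking expectations gives $\nu_a=\nu_a(\partial X)\nu$.

\emph{For the rest of this section we suppose that $\nu$ is absolutely continuous.} The letter $C$ denotes constants depending only on $\mu$.

Let $\PP_\gamma$ be the law of the two-sided path $(\gamma_k)_{k\in\Z}$ with $\gamma_0=\gamma$. Its past and its future are independent walks driven by $\check\mu$ and $\mu$. They converge to points $\xi$ and $\eta$, which are distinct because $\nu$ has no atoms.

The measure $\widehat\PP=\sum_\gamma\PP_\gamma$ is invariant under the time shift. A \emph{trajectory} is a path up to time shift. Each site is visited finitely many times, so the shift has a measurable fundamental domain, and $\widehat\PP$ descends to a $\sigma$-finite measure $\mathbf Q$ on trajectories. (This is the intensity of random interlacements~\cite{Te}.) We compute it by \emph{marking}: if a measurable rule selects one instant on each trajectory of a set $\mathcal A$, then $\mathbf Q(\mathcal A)$ is the $\widehat\PP$-measure of the paths in $\mathcal A$ whose selected instant is $0$.

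Let $J$ be the image of $\mathbf Q$ under the endpoint map $(\xi,\eta)$. The next lemma is the form of Furstenberg's correspondence that we need.

\begin{lemma}\label{l.current}
The group $\Gamma$ is a lattice, and $J=c\,\Theta\,d\xi\,d\eta$ for some $c>0$. Moreover, $\nu$ and $\check\nu$ have bounded densities with respect to the visual measure seen from $o$.
\end{lemma}

\begin{proof}
The product of $J$ with length along geodesics is a non-zero measure $\widetilde m$ on $T^1X$, invariant under $\Gamma$ and under the geodesic flow. Given a path, let $q_k$ be the nearest point to $\gamma_ko$ on the geodesic from $\xi$ to $\eta$. The segments $[q_k,q_{k+1}]$ have bounded length and cover this geodesic. Let $m_0$ be the $\PP_e$-average of the length measure on $[q_0,q_1]$, lifted to $T^1X$ along the geodesic. Then $m_0$ is finite and $\widetilde m\leq\sum_\gamma\gamma m_0$. So $\widetilde m$ descends to a \emph{finite} flow-invariant measure $m$ on $\Gamma\backslash T^1X$.

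A $\Gamma$-invariant set of pairs $(\xi,\eta)$ defines a shift-invariant event for the increments $(g_k)$. Thus $m$ is ergodic, and $m$-almost every geodesic ray equidistributes towards the normalization of $m$. This property depends only on the endpoint of the ray. It therefore holds for $\nu$-almost every endpoint, and hence on a set of positive Liouville measure.

On the other hand, by Moore's theorem every flow-invariant function which is square-integrable for the Liouville measure is constant. So, along Liouville-almost every ray, the time averages of a compactly supported continuous function tend to its mean if the volume is finite, and to $0$ otherwise. It follows that the volume is finite and that $m$ is a multiple of the Liouville measure.

Finally, mark the first visit to $e$ on the trajectories that visit $e$. This gives $a\otimes\nu\leq J$, where $a$ is the law of $\xi$ under $\PP_e$ restricted to the event that $\gamma_k\neq e$ for all $k<0$. The measure $a$ is non-zero by transience, and the inequality shows that it has no atoms. Choose disjoint closed sets $A_1,A_2\subset\partial X$ with $a(A_i)>0$. Outside any neighborhood of $A_i$, the measure $\nu\leq J(A_i\times\cdot)/a(A_i)$ has bounded density. Thus $\nu$ has bounded density everywhere. Marking the last visit to $e$ gives the same for $\check\nu$.
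\end{proof}

Write $\gamma o=(p(\gamma),h(\gamma))$. By (d), a step from $\gamma$ moves the point $p$ by $O(h(\gamma))$. The following lemma therefore says that the walk does not travel far at small heights.

\begin{lemma}\label{l.low}
For $b>0$, put $S_b^{\pm}=\sum_{k\geq0}h(\gamma_{\pm k})\mathbf 1_{\{h(\gamma_{\pm k})\leq b\}}$. There is $\kappa>0$ such that
$$\EE_\gamma\exp(\kappa S_b^\pm/b)\leq2\qquad\text{for all }\gamma\in\Gamma\text{ and }b>0.$$
\end{lemma}

\begin{proof}
We treat $S=S_b^+$, the other case being identical. As $\Gamma$ is a lattice, the semigroup generated by the support of $\check\mu$ is unbounded and strongly irreducible on $\C^{n+1}$. By Furstenberg's theorem on random matrix products \cite[Chapter~4]{BQ}, the quantity $\frac1k\EE\log\|g_k^{-1}\cdots g_1^{-1}u\|$ converges to a positive number, uniformly over unit vectors $u$. By (c), there is $k_0$ such that
$$\EE_\gamma\log\big(h(\gamma_{k_0})/h(\gamma)\big)\leq-1\qquad\text{for all }\gamma.$$
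This logarithm is uniformly bounded. Hence, for some $\zeta\in(0,1)$, we have $\EE_\gamma h(\gamma_{k_0})^\zeta\leq e^{-\zeta/2}h(\gamma)^\zeta$, and consequently $\sum_{k\geq0}\EE_\gamma h(\gamma_k)^\zeta\leq Ch(\gamma)^\zeta$.

Apply this at the first time that $h(\gamma_k)\leq b$, and use $h\leq b^{1-\zeta}h^\zeta$ for $h\leq b$. We get $\sup_\gamma\EE_\gamma S\leq Cb$. Expanding $S^j$ and using the Markov property (Khas'minskii's argument) gives $\EE_\gamma S^j\leq j!\,(Cb)^j$. So $\kappa=1/(2C)$ works.
\end{proof}

\subsection{A determinant criterion for singularity}
For a compact operator $T$ with singular values $\sigma_1\geq\sigma_2\geq\cdots$, put
$$\mathcal L(T):=\sum_i\log^+\sigma_i(T).$$
Thus $e^{\mathcal L(T)}$ is the supremum of $|\det(\langle Tf'_j,f_i\rangle)|$ over all pairs of finite orthonormal families $(f_i)$, $(f'_j)$ of equal size, the empty determinant being $1$.

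A \emph{test configuration} consists of
\begin{itemize}
\item a number $\ell\geq1$ and a bounded set $B\subset N$;
\item a $1$-Lipschitz function $\phi:N\to[0,\ell]$ vanishing outside $B$;
\item measurable sets $U,V\subset B$ at distance at least $1$ from each other.
\end{itemize}
It defines the Hilbert--Schmidt operator $T:L^2(V)\to L^2(U)$ with kernel
$$T(\xi,\eta)=e^{\phi(\eta)-\phi(\xi)}\,\Theta(\xi,\eta).$$

\begin{theorem}\label{t.criterion}
If the hitting measure of $\mu$ is not singular, then there are constants $c,C,C_1>0$ such that every test configuration satisfies
$$\mathcal L(cT)\leq C\,W,$$
where $W$ is the Lebesgue measure of the $C_1\ell$-neighborhood of $B$.
\end{theorem}

\begin{proof}
Let $c$ be given by Lemma~\ref{l.current}. Call $\gamma,\gamma'$ \emph{neighbors} if $\gamma^{-1}\gamma'$ or its inverse lies in the support of $\mu$. Choose $r\geq1$ bounding the distance between $\gamma o$ and $\gamma'o$ for neighbors, take $C_0$ from (d), and put
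$$C_1=2C_0^2,\qquad \delta=\min\{1,\kappa/(4C_0)\}.$$

\smallskip\noindent\emph{Step 1: the relevant sites.} Define
\begin{align*}
\mathcal S&=\{\gamma\in\Gamma:\ h(\gamma)\leq C_0\ell,\ \varrho(p(\gamma),B)\leq C_0\ell\},\\
F&=\{\gamma\in\mathcal S:\ h(\gamma)>\delta\}.
\end{align*}
The unit balls of $X$ around the points $\gamma o$, $\gamma\in\mathcal S$, have bounded overlap by discreteness. By (d), they lie over the $C_1\ell$-neighborhood of $B$. Comparing volumes by (a), we obtain
\begin{equation}\label{e.count}
\#\{\gamma\in\mathcal S:\ b/2<h(\gamma)\leq b\}\leq Cb^{-Q}W\qquad(b>0).
\end{equation}
Summing over dyadic values of $b$, we see that $F$ is finite and
\begin{equation}\label{e.F}
\sum_{\gamma\in F}(1+h(\gamma))\leq CW.
\end{equation}

Define $\phi$ on $\Gamma$ by $\phi(\gamma)=\phi(p(\gamma))$ if $h(\gamma)\leq\ell$, and $\phi(\gamma)=0$ otherwise. If $\gamma_ko\to\eta\in N$, then $\phi(\gamma_k)\to\phi(\eta)$. For neighbors $\gamma,\gamma'$, we have $|\phi(\gamma)-\phi(\gamma')|\leq C_0h(\gamma)$. This follows from (d) if both heights are at most $\ell$, and from $\ell\leq C_0h(\gamma)$ otherwise. Moreover, the difference vanishes unless $\gamma\in\mathcal S$. Setting $Y(\gamma)=C_0h(\gamma)\mathbf 1_{\mathcal S\setminus F}(\gamma)$, we get
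\begin{equation}\label{e.step}
|\phi(\gamma)-\phi(\gamma')|\leq
\begin{cases}C_0h(\gamma)&\text{if }\gamma\in F,\\ Y(\gamma)&\text{if }\gamma\notin F.\end{cases}
\end{equation}
By Lemma~\ref{l.low} and the choice of $\delta$,
\begin{equation}\label{e.moment}
\EE_\gamma\exp\Big(2\sum_{k\geq0}Y(\gamma_{\pm k})\Big)\leq2\qquad(\gamma\in\Gamma).
\end{equation}

\smallskip\noindent\emph{Step 2: cutting the trajectories at $F$.} For $\gamma,\gamma'\in F$, we introduce the following objects under $\PP_\gamma$:
\begin{itemize}
\item $a_\gamma$ is the law of $\xi$, restricted to the event that $\gamma_k\notin F$ for all $k<0$;
\item $b_\gamma$ is the law of $\eta$, restricted to the event that $\gamma_k\notin F$ for all $k>0$;
\item $P(\gamma,\gamma')$ is the probability that the walk returns to $F$ and that its first return is at $\gamma'$.
\end{itemize}
The matrix $(I-P)^{-1}$ is the restriction of $G$ to $F\times F$, so
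\begin{equation}\label{e.green}
|\det(I-P)|^{-1}\leq\|G\|^{\#F}\leq e^{CW}.
\end{equation}
Let $J_0$ be the contribution to $J$ of the trajectories that avoid $F$. On the other trajectories, mark the first visit to $F$ and then sum over the last visit. This gives
$$J=J_0+\sum_{\gamma,\gamma'\in F}(I-P)^{-1}(\gamma,\gamma')\;a_\gamma\otimes b_{\gamma'}.$$
All these measures are absolutely continuous, and we identify them with their densities. Since $a_\gamma\leq\gamma\check\nu$ and $b_\gamma\leq\gamma\nu$, Lemma~\ref{l.current} and (b) show that $a_\gamma$ and $b_\gamma$ are bounded by $C\delta^{-Q}$. Also, $0\leq J_0\leq c\,\Theta\leq c$ on $U\times V$.

We now insert the weights:
\begin{align*}
\widetilde a_\gamma(\xi)&=e^{\phi(\gamma)-\phi(\xi)}a_\gamma(\xi),&
\widetilde P(\gamma,\gamma')&=e^{\phi(\gamma')-\phi(\gamma)}P(\gamma,\gamma'),\\
\widetilde b_\gamma(\eta)&=e^{\phi(\eta)-\phi(\gamma)}b_\gamma(\eta),&
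T_0(\xi,\eta)&=e^{\phi(\eta)-\phi(\xi)}J_0(\xi,\eta).
\end{align*}
Then $\det(I-\widetilde P)=\det(I-P)$ and, on $U\times V$,
\begin{equation}\label{e.decomposition}
cT=T_0+\sum_{\gamma,\gamma'\in F}(I-\widetilde P)^{-1}(\gamma,\gamma')\;\widetilde a_\gamma\otimes\widetilde b_{\gamma'}.
\end{equation}
Sum \eqref{e.step} along a path which starts at $\gamma\in F$ and runs until it returns to $F$ or reaches the boundary. Together with \eqref{e.moment} and the bound on the densities, this yields
\begin{equation}\label{e.rows}
\|\widetilde a_\gamma\|_{L^2}+\|\widetilde b_\gamma\|_{L^2}+\sum_{\gamma'\in F}\widetilde P(\gamma,\gamma')\leq Ce^{C_0h(\gamma)}.
\end{equation}

\smallskip\noindent\emph{Step 3: the trajectories that avoid $F$.} We claim that
\begin{equation}\label{e.HS}
\iint_{U\times V}T_0^2\leq CW.
\end{equation}
Take a trajectory from $\xi\in U$ to $\eta\in V$ which avoids $F$, and put $S=\sum_{k\in\Z}Y(\gamma_k)$. By \eqref{e.step}, $\phi(\eta)-\phi(\xi)\leq S$.

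We also have $S\geq1$. Suppose that $S<1$. For all sufficiently negative $k$, the site $\gamma_k$ lies in $\mathcal S\setminus F$. If $\gamma_j\in\mathcal S\setminus F$ for all $j\leq k$, then (d) gives $\varrho(\xi,p(\gamma_{k+1}))\leq S$ and $h(\gamma_{k+1})\leq C_0\delta$, so $\gamma_{k+1}\in\mathcal S\setminus F$ too. By induction $\varrho(\xi,\eta)\leq S<1$, contrary to the assumption on $U$ and $V$.

The heights tend to $0$ at both ends of the trajectory. So we can mark the first instant at which $Y(\gamma_k)$ is maximal. If this instant is $0$ and $b=h(\gamma_0)$, then $S\leq C_0(S_b^++S_b^-)$. The number $u=\kappa/(C_0b)$ is at least $4$, and $S\geq1$, so $e^{2S}\leq e^{-u/2}e^{uS}$. Using Lemma~\ref{l.low}, the independence of past and future, and \eqref{e.count}, we find
$$\iint_{U\times V}e^{2(\phi(\eta)-\phi(\xi))}J_0\ \leq\sum_{\gamma\in\mathcal S\setminus F}4\exp\Big(-\frac{\kappa}{2C_0h(\gamma)}\Big)\leq CW.$$
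Since $J_0\leq c$ on $U\times V$, this proves \eqref{e.HS}.

\smallskip\noindent\emph{Step 4: Hadamard's inequality.} Let $(f_i)$ and $(f'_j)$ be orthonormal families of the same finite size in $L^2(U)$ and $L^2(V)$. The kernel of $T$ being real, we may take them real. Form the matrices
$$\mathsf A_{i\gamma}=\langle\widetilde a_\gamma,f_i\rangle,\qquad \mathsf B_{\gamma j}=\langle\widetilde b_\gamma,f'_j\rangle,\qquad \mathsf T_{ij}=\langle T_0f'_j,f_i\rangle.$$
By \eqref{e.decomposition} and the Schur complement formula,
$$\det(I-P)\cdot\det\big(\langle cTf'_j,f_i\rangle\big)=\det\begin{pmatrix}I-\widetilde P&-\mathsf B\\ \mathsf A&\mathsf T\end{pmatrix}.$$
In the block matrix, divide the column indexed by each $\gamma\in F$ by $e^{C_0h(\gamma)}$. By \eqref{e.F}, this divides the determinant by at most $e^{CW}$. We estimate the rows of the resulting matrix with Bessel's inequality.

By \eqref{e.rows}, the row indexed by $\gamma\in F$ has Euclidean norm at most $Ce^{C_0h(\gamma)}$. The product of these norms is at most $e^{CW}$. By \eqref{e.rows} and \eqref{e.HS}, the squared norms of the remaining rows add up to at most $C\,\#F+CW$. Since $t\leq e^{t^2}$ for $t\geq 0$, the product of their norms is also at most $e^{CW}$, whatever the size of the families. Hadamard's inequality and \eqref{e.green} now give $|\det(\langle cTf'_j,f_i\rangle)|\leq e^{CW}$.
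\end{proof}

\begin{remark}
In the conclusion of Theorem~\ref{t.criterion}, the walk and the lattice survive only through the constants. This is why a single family of test configurations will exclude all of them at once.
\end{remark}

\section{Application to discrete subgroups of $\SU$}\label{s.application}

\subsection{The Liouville kernel on a slab}
Our main result is the following.

\begin{theorem}\label{t.main}
Let $n\geq2$, and let $\mu$ be a finitely supported probability measure on $\SU$ whose support generates a non-elementary discrete group. Then the hitting measure of $\mu$ is singular with respect to Lebesgue measure on $\partial X$.
\end{theorem}

Let us describe the test configurations. Write $z=(x+iy,w)$ with $w\in\C^{n-2}$, and let $N_0$ be the subgroup $\{x=0\}$. Each point of $N$ is uniquely a product $u\cdot((x,0),0)$ with $u=((iy,w),s)\in N_0$, where $s=t-2xy$. In the coordinates $(u,x)$, Lebesgue measure is $du\,dx$, with $du=dy\,dw\,ds$. The ball $B_R=\{u\in N_0:|u|\leq R\}$ has volume proportional to $R^{Q-1}$.

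Given $R\geq\ell\geq4$, put
$$U_0=[0,\ell]\cap\bigcup_{j\in\Z}[4j,4j+1],\qquad V_0=[0,\ell]\cap\bigcup_{j\in\Z}[4j+2,4j+3].$$
The sets $U=B_R\times U_0$ and $V=B_R\times V_0$ are at distance at least $1$, and both lie in the slab $Z=B_R\times[0,\ell]$. The function
$$\phi(p)=\min\big\{x(p)^+,\,(\ell-\varrho(p,Z))^+\big\}$$
is $1$-Lipschitz, equals $x$ on $Z$, and vanishes outside the $\ell$-neighborhood $B$ of $Z$. Denote by $T_{\ell,R}$ the operator of this test configuration.

On the $C_1\ell$-neighborhood of $B$, we have $|x|=O(\ell)$ and $|u|=O(R)$. So, if Theorem~\ref{t.main} were false, Theorem~\ref{t.criterion} would provide $c,C>0$ with
\begin{equation}\label{e.upper}
\mathcal L(cT_{\ell,R})\leq C\,\ell\,\vol(B_R)\qquad\text{for all }R\geq\ell\geq4.
\end{equation}

We will contradict \eqref{e.upper} in two steps. The first one reduces $T_{\ell,R}$ to operators in one variable. For $\lambda>0$, consider the harmonic oscillator
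$$H_\lambda=-\frac1{4\lambda}\frac{d^2}{dx^2}+4\lambda x^2.$$
By Mehler's formula, the kernel of $e^{-vH_\lambda}$ is
\begin{equation}\label{e.Mehler}
M^\lambda_v(x,x')=\Big(\frac{2\lambda}{\pi\sinh2v}\Big)^{1/2}e^{-\lambda(x-x')^2\coth v-\lambda(x+x')^2\tanh v}.
\end{equation}
For an integer $m\geq0$ and $x\neq x'$, set
\begin{equation}\label{e.K}
K_{\lambda,m}(x,x')=\int_0^\infty\frac{e^{-(2m+n-2)v}}{(\sinh v)^{n+1}}\,M_v^\lambda(x,x')\,dv.
\end{equation}

\begin{proposition}\label{p.fibres}
There is $c_n>0$ with the following property. For $\lambda>0$, $k\in\R$ and $m\geq0$, let $T_{\lambda,k,m}:L^2(V_0)\to L^2(U_0)$ have the kernel
$$c_n\lambda^n\,e^{x'-x}\,K_{\lambda,m}\Big(x-\frac k{4\lambda},\,x'-\frac k{4\lambda}\Big).$$
Then, for all $c>0$ and $\ell\geq4$,
$$\lim_{R\to\infty}\frac{\mathcal L(cT_{\ell,R})}{\vol(B_R)}\geq\int_0^\infty\!\!\int_\R\Big(\frac{2\lambda}\pi\Big)^{n-2}\sum_{\mathbf j\in\Z_{\geq0}^{n-2}}\mathcal L(cT_{\lambda,k,|\mathbf j|})\,\frac{dk\,d\lambda}{4\pi^2}.$$
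Here $|\mathbf j|$ is the sum of the entries of $\mathbf j$. For $n=2$ the sum has a single term, with $|\mathbf j|=0$.
\end{proposition}

The second step shows that the kernels \eqref{e.K} have many singular values which are not too small.

\begin{proposition}\label{p.singular}
There is $A=A(n)\geq1$ with the following property. Let $\Lambda\geq1$, let $0\leq m\leq\Lambda$, and let $E\subset[-2,-1]$ and $E'\subset[1,2]$ have measure at least $1/8$. Then the operator $K_{\Lambda,m}:L^2(E')\to L^2(E)$ has at least $\lfloor\Lambda\rfloor$ singular values greater than or equal to $e^{-A\Lambda}$.
\end{proposition}

The next two subsections prove these propositions, and the last one combines them.

\subsection{Separation of variables}
We prove Proposition~\ref{p.fibres}. Fix $\ell$, and let
$$T:L^2(N_0\times V_0)\to L^2(N_0\times U_0)$$
have the kernel $e^{x'-x}\Theta$, so that $T_{\ell,R}$ is its compression to $B_R$. The kernel is invariant under left translations by $N_0$. It is $O_\ell\big((1+|u^{-1}u'|)^{-2Q}\big)$, which is integrable on $N_0$. In particular, $T$ is bounded.

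In our coordinates, $\Theta=(r^4+\tau^2)^{-n}$, where
\begin{align*}
r^2&=(x-x')^2+(y-y')^2+|w-w'|^2,\\
\tau&=s-s'+2(x+x')(y-y')+2\im\langle w,w'\rangle.
\end{align*}
We first take the Fourier transform in $s$, at a frequency $\lambda>0$. Write each factor $(r^2\pm i\tau)^{-n}$ as $\frac1{(n-1)!}\int_0^\infty a^{n-1}e^{-a(r^2\pm i\tau)}da$. Then
\begin{align*}
\int_\R\frac{e^{-i\lambda\tau}\,d\tau}{(r^4+\tau^2)^n}
&=\frac{2\pi}{(n-1)!^2}\int_0^\infty\big(a(a+\lambda)\big)^{n-1}e^{-(2a+\lambda)r^2}\,da\\
&=\frac{2\pi}{(n-1)!^2}\Big(\frac\lambda2\Big)^{2n-1}\int_0^\infty\frac{e^{-\lambda r^2\coth v}}{(\sinh v)^{2n}}\,dv,
\end{align*}
by the substitution $2a+\lambda=\lambda\coth v$. (Formulas of this kind are used for fractional powers of the sublaplacian in~\cite{RT}.) Hence, at frequency $\lambda$, the kernel $\Theta$ becomes
$$c_n\lambda^n\int_0^\infty\frac{\Phi_v\,\Psi_v}{(\sinh v)^{n+1}}\,dv,$$
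where $c_n>0$ and
\begin{align*}
\Phi_v&=\frac\lambda{\pi\sinh v}\,e^{-\lambda((x-x')^2+(y-y')^2)\coth v+2i\lambda(x+x')(y-y')},\\
\Psi_v&=\Big(\frac\lambda{\pi\sinh v}\Big)^{n-2}e^{-\lambda|w-w'|^2\coth v+2i\lambda\im\langle w,w'\rangle}.
\end{align*}

Next we take the Fourier transform in $y$, at a frequency $k$. A Gaussian integral turns $\Phi_v$ into $M_v^\lambda(x-\frac k{4\lambda},x'-\frac k{4\lambda})$.

Finally, $\Psi_v$ is the heat kernel of a constant magnetic field on $\C^{n-2}$. Its decomposition into Landau levels (the special Hermite expansion, see~\cite{Th}) is
$$\Psi_v=\sum_{\mathbf j\in\Z_{\geq0}^{n-2}}e^{-(2|\mathbf j|+n-2)v}\,\Pi_{\mathbf j}.$$
The $\Pi_{\mathbf j}$ are mutually orthogonal projections whose sum is the identity, and their kernels equal $(2\lambda/\pi)^{n-2}$ on the diagonal.

Thus $T$ acts at the frequencies $(\lambda,k)$ as $\bigoplus_{\mathbf j}T_{\lambda,k,|\mathbf j|}\otimes\Pi_{\mathbf j}$. Negative $\lambda$ is handled by complex conjugation. Write $\omega=(\lambda,k,\mathbf j)$ and $T_\omega$ for the corresponding operator. Let $d\omega$ be the product of $(2|\lambda|/\pi)^{n-2}\,dk\,d\lambda/4\pi^2$ with the counting measure in $\mathbf j$.

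We conclude by the usual proof of Szeg\H o's limit theorem. For $j\geq1$, the trace of $(T_{\ell,R}^*T_{\ell,R})^j$ is an integral over $2j$ points whose $N_0$-coordinates lie in $B_R$. Write these coordinates as $u,uu_2,\dots,uu_{2j}$. For fixed $u_2,\dots,u_{2j}$, the proportion of $u\in B_R$ for which they all lie in $B_R$ tends to $1$. By dominated convergence,
$$\frac{\tr(T_{\ell,R}^*T_{\ell,R})^j}{\vol(B_R)}\longrightarrow\int_{V_0}(T^*T)^j\big((e,x),(e,x)\big)\,dx=\int\tr(T_\omega^*T_\omega)^j\,d\omega.$$
The equality is Plancherel's formula for the square-integrable kernels of $T$ and $T(T^*T)^{j-1}$.

The function $t\mapsto t^{-1}\log^+(c\sqrt t)$ is continuous on $[0,\|T\|^2]$. Approximate it uniformly by polynomials, and control the error by the case $j=1$. We obtain
$$\frac{\mathcal L(cT_{\ell,R})}{\vol(B_R)}\longrightarrow\int\mathcal L(cT_\omega)\,d\omega.$$
Discarding the frequencies $\lambda<0$ proves Proposition~\ref{p.fibres}.

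\subsection{Singular values in one variable}
We prove Proposition~\ref{p.singular}. In this subsection $C$ depends only on $n$. Put $I=[-2,-1]$, $I'=[1,2]$, $q=\lfloor\Lambda\rfloor$, $H=H_\Lambda$ and $K=K_{\Lambda,m}$.

We begin with the case $E=I$, $E'=I'$. Expanding $(\sinh v)^{-n-1}$ in powers of $e^{-v}$ in \eqref{e.K} gives an identity between positive kernels on $I\times I'$:
\begin{equation}\label{e.resolvents}
K=2^{n+1}\sum_{j\geq0}\binom{j+n}n(H+e_j)^{-1},\qquad e_j=2j+2m+2n-1.
\end{equation}
For $j<q$ we have $e_j\leq C\Lambda$. So \eqref{e.Mehler} shows that, on $I\times I'$,
\begin{equation}\label{e.resolvent-lower}
(H+e_j)^{-1}(x,x')\geq\int_1^2e^{-e_jv}M_v^\Lambda(x,x')\,dv\geq e^{-C\Lambda}\qquad(j<q).
\end{equation}

Take a fixed smooth probability density supported in $[5/4,7/4]$, and convolve it with $2q$ copies of the uniform density on a centered interval of length $1/(8q)$. The result is a smooth probability density $\beta$, supported in $I'$, with $\|\beta^{(i)}\|_\infty\leq C(16q)^i$ for $i\leq2q$. Let $\alpha(x)=\beta(-x)$.

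Let $P$ be a real polynomial of degree less than $q$, and put $|P|=\max_{j<q}|P(-e_j)|$. For every $j\geq0$, the operator $(H+e_j)^{-1}\big(P(H)^2-P(-e_j)^2\big)$ is a polynomial in $H$, and hence a differential operator. Since $\alpha$ and $\beta$ have disjoint supports,
$$\big\langle(H+e_j)^{-1}P(H)\beta,\,P(H)\alpha\big\rangle=P(-e_j)^2\,\big\langle(H+e_j)^{-1}\beta,\alpha\big\rangle\geq0.$$
We sum these identities by \eqref{e.resolvents}, keep the terms $j<q$, and use \eqref{e.resolvent-lower}:
\begin{equation}\label{e.form}
\big\langle KP(H)\beta,\,P(H)\alpha\big\rangle\geq e^{-C\Lambda}|P|^2.
\end{equation}

In the other direction, we claim that
\begin{equation}\label{e.norms}
\|P(H)\alpha\|_{L^2}=\|P(H)\beta\|_{L^2}\leq e^{C\Lambda}|P|.
\end{equation}
For a smooth function $f$ supported in $I'$, let $\|f\|_{(a)}=\max_{i\leq a}(16q)^{-i}\|f^{(i)}\|_\infty$. Leibniz's rule gives
$$\|(H+e_i)f\|_{(a-2)}\leq Cq\,\|f\|_{(a)}\qquad(i<q,\ 2\leq a\leq2q).$$
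By Lagrange interpolation,
$$P(H)\beta=\sum_{j<q}P(-e_j)\prod_{i<q,\ i\neq j}\frac{H+e_i}{e_i-e_j}\,\beta.$$
The product of the denominators has absolute value $2^{q-1}j!\,(q-1-j)!\geq(q-1)!$. So each term is bounded by $|P|\,(Cq)^q/(q-1)!$, and \eqref{e.norms} follows.

By \eqref{e.form} and \eqref{e.norms}, the functions $f=P(H)\beta$ form a space of dimension $q$ on which
\begin{equation}\label{e.intervals}
\|Kf\|_{L^2(I)}\geq e^{-C\Lambda}\|f\|_{L^2(I')}.
\end{equation}
This is the proposition for the full intervals.

To pass to subsets, we use analyticity. Let $\Omega$ be the $1/4$-neighborhood of $I$ in $\C$. For $x\in\Omega$ and $x'\in I'$, we have $\operatorname{Re}(x-x')^2\geq1$ and $|x+x'|^2\leq2$. By \eqref{e.Mehler} and \eqref{e.K}, the function $\psi=Kf$ is therefore holomorphic on $\Omega$, and
\begin{equation}\label{e.holomorphic}
\sup_\Omega|\psi|\leq e^{C\Lambda}\|f\|_{L^2(I')}.
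\end{equation}
By Chebyshev's inequality, the closed subset of $I$ where $|\psi|\leq4\|\psi\|_{L^2(E)}$ has length at least $1/16$, and so capacity at least $1/64$. Its harmonic measure in $\Omega$, seen from any point of $I$, is then at least an absolute constant $\vartheta\in(0,1)$. The two-constants theorem (see~\cite{Ra}) gives
$$\sup_I|\psi|\leq\big(4\|\psi\|_{L^2(E)}\big)^\vartheta\big(\sup_\Omega|\psi|\big)^{1-\vartheta}.$$
Combining this with \eqref{e.intervals} and \eqref{e.holomorphic}, we see that \eqref{e.intervals} remains true with $L^2(E)$ in place of $L^2(I)$, for a larger $C$.

Thus $K:L^2(I')\to L^2(E)$ has $q$ singular values which are at least $e^{-C\Lambda}$. So does its adjoint, which is therefore bounded below by $e^{-C\Lambda}$ on a $q$-dimensional subspace of $L^2(E)$. The same analyticity argument, now in the variable $x'$, replaces $I'$ by $E'$. This proves Proposition~\ref{p.singular}.

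\subsection{End of the proof of Theorem~\ref{t.main}}
Suppose that \eqref{e.upper} holds. Put $\epsilon=1/(2A)$, and attach to each frequency $\lambda>0$ the quantities
$$D=\frac\epsilon\lambda,\qquad\Lambda=\lambda D^2=\frac{\epsilon^2}\lambda.$$
Note that $A\Lambda=D/2$. Choose $\lambda_0>0$, depending only on $n$ and $c$, such that
$$\Lambda\geq1,\qquad D\geq8,\qquad c\,c_n\lambda^ne^{D/2}\geq1\qquad\text{for all }0<\lambda\leq\lambda_0.$$
For large $\ell$, we consider the parameters satisfying
\begin{equation}\label{e.range}
\frac{8\epsilon}\ell\leq\lambda\leq\lambda_0,\qquad x_0:=\frac k{4\lambda}\in\Big[\frac\ell4,\frac{3\ell}4\Big],\qquad m\leq\Lambda.
\end{equation}

The intervals $x_0+DI$ and $x_0+DI'$ are contained in $[0,\ell]$. They meet $U_0$ and $V_0$, respectively, in sets $x_0+DE$ and $x_0+DE'$, where $E$ and $E'$ have measure at least $1/8$. Compress $T_{\lambda,k,m}$ to these sets, which can only decrease its singular values.

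There, each of the factors $e^{x_0-x}$ and $e^{x'-x_0}$ is at least $e^D$. Moreover, the substitution $x=x_0+D\widetilde x$ gives a unitary equivalence between the kernel $K_{\lambda,m}(x-x_0,x'-x_0)$ on these sets and the kernel $K_{\Lambda,m}$ on $E\times E'$. By Proposition~\ref{p.singular}, the operator $cT_{\lambda,k,m}$ has $\lfloor\Lambda\rfloor$ singular values which are at least
$$c\,c_n\lambda^ne^{2D-A\Lambda}\geq e^D.$$
Hence, in the range \eqref{e.range},
$$\mathcal L(cT_{\lambda,k,m})\geq\lfloor\Lambda\rfloor D\geq\frac{\epsilon^3}{2\lambda^2}.$$

For a given $\lambda$, the admissible values of $k$ fill an interval of length $2\lambda\ell$. The number of $\mathbf j$ with $|\mathbf j|\leq\Lambda$ is at least $\Lambda^{n-2}/(n-2)!$. Its product with $(2\lambda/\pi)^{n-2}$ is bounded below, because $\lambda\Lambda=\epsilon^2$. So Proposition~\ref{p.fibres} gives a constant $c'>0$, depending only on $n$, such that
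\begin{equation}\label{e.lower}
\lim_{R\to\infty}\frac{\mathcal L(cT_{\ell,R})}{\vol(B_R)}\geq c'\ell\int_{8\epsilon/\ell}^{\lambda_0}\frac{d\lambda}\lambda=c'\ell\,\log\frac{\lambda_0\ell}{8\epsilon}.
\end{equation}
For large $\ell$ this contradicts \eqref{e.upper}. Theorem~\ref{t.main} is proved.

\section{Entropy and dimension for cocompact lattices}\label{s.entropy}

Let $\Gamma$ be a cocompact lattice of $\operatorname{PU}(n,1)$, and choose $o$ with trivial stabilizer. A finitely supported probability measure $\mu$ on $\Gamma$ has an asymptotic entropy and a drift,
$$\mathfrak h=\lim_{k\to\infty}-\frac1k\sum_\gamma\mu^{*k}(\gamma)\log\mu^{*k}(\gamma),\qquad \mathfrak l=\lim_{k\to\infty}\frac1k\,\EE_e\operatorname{dist}(o,\gamma_ko).$$
The volume entropy of $X$ is $2n$, so Guivarc'h's inequality reads $\mathfrak h\leq2n\,\mathfrak l$. Theorem~\ref{t.main} excludes the case of equality.

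\begin{theorem}\label{t.dimension}
Suppose that $\mu$ is symmetric and that its finite support generates $\Gamma$. Then $\mathfrak h<2n\,\mathfrak l$, and the Hausdorff dimension of the hitting measure in the Kor\'anyi metric is strictly less than $2n$.
\end{theorem}

\begin{proof}
For such measures, S. Blach\`ere, P. Ha\"issinsky and P. Mathieu \cite[Theorems~1.3 and~1.5]{BHM} proved two facts. First, equality holds in Guivarc'h's inequality if and only if $\nu$ is equivalent to the Patterson--Sullivan measure, which here is the visual measure. Second, the dimension of $\nu$ for a visual metric of parameter $a$ is $\mathfrak h/(a\,\mathfrak l)$. On bounded subsets of $N$, such a metric is comparable to $\varrho^a$. Both assertions therefore follow from Theorem~\ref{t.main}.
\end{proof}

\begin{remark}
The divergence in \eqref{e.lower} depends on the center of $N$ being one-dimensional. For quaternionic hyperbolic spaces and the Cayley plane, the central frequency ranges over $\R^3$ and $\R^7$, where $1/|\lambda|$ is locally integrable. Our argument does not decide the conjecture for cocompact lattices acting on those spaces.
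\end{remark}

\begin{thebibliography}{BHM}

\bibitem[BPS]{BPS} B. B\'ar\'any, M. Pollicott and K. Simon, \emph{Stationary measures for projective transformations: the Blackwell and Furstenberg measures}, J. Stat. Phys. 148 (2012).

\bibitem[Be]{Be} T. B\'enard, \emph{Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\mathbb R)$}, arXiv:2609.17506.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem[BHM]{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Bog]{Bog} N. Bogachev, \emph{Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357.

\bibitem[Bou]{Bou} J. Bourgain, \emph{Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity}, Lecture Notes in Math. 2050, Springer, 2012.

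\bibitem[CT]{CT} J.-M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem[EM]{EM} A. Eskin and C. Matheus, \emph{A coding-free simplicity criterion for the Lyapunov exponents of Teichm\"uller curves}, Geom. Dedicata 179 (2015); arXiv:1210.2157.

\bibitem[Fu]{Fu} H. Furstenberg, \emph{Random walks and discrete subgroups of Lie groups}, Advances in Probability and Related Topics, vol.~1, Dekker, 1971.

\bibitem[GT]{GT} I. Gekhtman and G. Tiozzo, \emph{Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[Go]{Go} W. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem[GLJ]{GLJ} Y. Guivarc'h and Y. Le Jan, \emph{Asymptotic winding of the geodesic flow on modular surfaces and continuous fractions}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

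\bibitem[Ka]{Ka} V. Kaimanovich, \emph{Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces}, J. Reine Angew. Math. 455 (1994).

\bibitem[KLP]{KLP} V. Kaimanovich and V. Le Prince, \emph{Matrix random products with singular harmonic measure}, Geom. Dedicata 150 (2011); arXiv:0807.1015.

\bibitem[KZ]{KZ} D. M. Kim and A. Zimmer, \emph{A note on the singularity conjecture for infinite covolume discrete subgroups}, arXiv:2508.05756.

\bibitem[KT]{KT} P. Kosenko and G. Tiozzo, \emph{Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115.

\bibitem[LS]{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem[Ra]{Ra} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem[RT]{RT} L. Roncal and S. Thangavelu, \emph{Hardy's inequality for fractional powers of the sublaplacian on the Heisenberg group}, Adv. Math. 302 (2016).

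\bibitem[Te]{Te} A. Teixeira, \emph{Interlacement percolation on transient weighted graphs}, Electron. J. Probab. 14 (2009).

\bibitem[Th]{Th} S. Thangavelu, \emph{Lectures on Hermite and Laguerre expansions}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
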